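\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\n}{\mathbf n}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\title[Favard and Jackson constants in several variables]{On the exact constants in the Favard and Jackson theorems for functions of several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We find the best uniform approximation of the real Lipschitz class on the torus $\T^d$ by trigonometric polynomials of degree less than $n_j$ in the $j$th variable. In every dimension and for all degrees it equals $\frac\pi2(n_1^{-2}+\dots+n_d^{-2})^{1/2}$. We also find the exact value for classes given by a concave modulus of continuity, and prove Jackson's inequality with the sharp constant one. This extends the theorems of Favard, Akhiezer--Krein and Korneichuk to several variables. For a general convex spectrum, and on spheres, the same argument halves the bounds given by positive kernels.

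For $d\geq2$ the constant is \emph{strictly smaller} than the corresponding Bohr constant, and no linear method attains it. The proof uses an explicit coupling of two measures with the same low Fourier coefficients.
\end{abstract}
\maketitle

\section{The Favard and Korneichuk theorems}\label{sec:classical}

Let $f$ be a real $2\pi$-periodic function, and let $E_{n-1}(f)$ be its uniform distance from the trigonometric polynomials of degree less than $n$. In 1937 Favard~\cite{Favard} and Akhiezer and Krein~\cite{AK} proved that
\begin{equation}\label{eq:Favard}
 E_{n-1}(f)\leq\frac{\pi}{2n}\Lip f,
\end{equation}
with equality for a sawtooth function of period $2\pi/n$. Two years earlier Bohr~\cite{Bohr} had obtained the same sharp bound for $\norm f_\infty$ when $\widehat f(k)=0$ for $|k|<n$. Both results follow from the best $L^1$ approximation of one convolution kernel. In particular, a linear method attains~\eqref{eq:Favard}.

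Korneichuk extended~\eqref{eq:Favard} to arbitrary continuous functions; see~\cite{K62} and~\cite{Kbook}. If $\omega$ is a concave modulus of continuity, then
\begin{equation}\label{eq:Korneichuk}
 \sup\{E_{n-1}(f):\ |f(x)-f(y)|\leq\omega(|x-y|)\}=\frac12\,\omega\Bigl(\frac\pi n\Bigr).
\end{equation}
Moreover, every continuous $f$ satisfies
\begin{equation}\label{eq:Jackson}
 E_{n-1}(f)\leq\frac{m+1}2\,\omega\Bigl(f,\frac\pi{mn}\Bigr),\qquad m=1,2,\ldots,
\end{equation}
where $\omega(f,\cdot)$ is the modulus of continuity of $f$. For $m=1$ this is Jackson's inequality with constant one.

The two kinds of sharpness differ. Estimates~\eqref{eq:Favard} and~\eqref{eq:Korneichuk} are exact for each $n$. The constant in~\eqref{eq:Jackson} is the least one valid for all $n$ together.

\section{Approximation of functions of several variables}\label{sec:several}

Let $\T^d=(\R/2\pi\Z)^d$. Write $|t|_\T=\dist(t,2\pi\Z)$, and equip $\T^d$ with its Euclidean distance
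\[
 \rho(x,y)=\Bigl(\sum_{j=1}^d|x_j-y_j|_\T^2\Bigr)^{1/2}.
\]
The quantities $\Lip f$ and $\omega(f,\delta)$ refer to this distance. \emph{All functions to be approximated are real-valued.}

Let $V\subset\R^d$ be a bounded open convex set, symmetric about the origin. Denote by $T_V$ the real trigonometric polynomials with frequencies in $V\cap\Z^d$, and by $E_V(f)$ the uniform distance from $f$ to $T_V$. Our main case is the box $V=\prod_j(-n_j,n_j)$, where $\n=(n_1,\ldots,n_d)$ is a vector of positive integers. We then write $T_\n$ and $E_\n(f)$, and put
\begin{equation}\label{eq:hn}
 h_\n=\pi\Bigl(\frac1{n_1^2}+\dots+\frac1{n_d^2}\Bigr)^{1/2}.
\end{equation}
The Favard and Bohr constants are, respectively,
\begin{align}
 K(\n)&=\sup\{E_\n(f):\ \Lip f\leq1\},\label{eq:K}\\
 H(\n)&=\sup\{\norm f_\infty:\ \Lip f\leq1,\ f\perp T_\n\}.\label{eq:H}
\end{align}

The order of approximation in several variables is classical. Explicit constants come from positive kernels, as in the work of Newman and Shapiro~\cite{NS} and Yudin~\cite{Y76}. Yudin's kernel is $|\widehat u|^2$, suitably normalized, where $u$ is the first Dirichlet eigenfunction of $V/2$. Its second moment is $4\lambda_1(V)$, where $\lambda_1(V)$ is the first Dirichlet eigenvalue of $V$. Hence
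\begin{equation}\label{eq:Yudin}
 E_V(f)\leq2\sqrt{\lambda_1(V)}\,\Lip f,\qquad
 E_V(f)\leq2\,\omega\bigl(f,2\sqrt{\lambda_1(V)}\bigr).
\end{equation}
For the box, $2\sqrt{\lambda_1(V)}=h_\n$. Related estimates in the Wasserstein metric are given in~\cite{CHKW}.

Sharp Jackson inequalities on $\T^d$ were found by Yudin~\cite{Y81} in $L^2$ and by Ivanov~\cite{Ivanov} in $L^p$ for $1\leq p<2$. In the uniform norm, as far as we know, the exact forms of~\eqref{eq:Favard}--\eqref{eq:Jackson} have remained unknown for every $d\geq2$.

Our comparison of the Favard and Bohr constants follows a recent paper of Solyanik~\cite{Solyanik} on functions with bounded Laplacian on the sphere. He proves that on $S^2$ and $S^3$ the Favard constant is strictly smaller than the Bohr constant. His argument passes to measures annihilating the polynomials. The kernel estimate treats the points of such a measure one at a time, and their contributions cannot all have the same phase.

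We also pass to annihilating measures, and use a kernel that depends on the measure. For the box it gives the complete answer:
\[
 K(\n)=\frac{h_\n}2,\qquad E_\n(f)\leq\omega(f,h_\n).
\]
So both bounds in~\eqref{eq:Yudin} can be divided by two, and for the box they then become sharp.

Section~\ref{sec:dual} reduces the problem to the transport of one measure to another. Sections~\ref{sec:coupling} and~\ref{sec:torus} construct the transport plan and estimate its cost. The analogues of~\eqref{eq:Favard} and~\eqref{eq:Korneichuk} are proved in Section~\ref{sec:Favard}, and that of~\eqref{eq:Jackson} in Section~\ref{sec:Jackson}. Section~\ref{sec:Bohr} shows that linear methods are worse when $d\geq2$. Sections~\ref{sec:convex} and~\ref{sec:sphere} treat convex spectra and spheres, where we obtain upper bounds but not, in general, exact constants.

\section{Dual representation by pairs of measures}\label{sec:dual}

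Call two probability measures $\mu,\nu$ on $\T^d$ \emph{matched on $V$} if their Fourier coefficients agree on $V\cap\Z^d$. For every continuous $f$,
\begin{equation}\label{eq:dual}
 E_V(f)=\frac12\max\Bigl\{\int f\,d\mu-\int f\,d\nu:\ \mu,\nu\text{ matched on }V\Bigr\}.
\end{equation}
Indeed, for a matched pair the measure $(\mu-\nu)/2$ annihilates $T_V$ and has norm at most one. This gives one inequality. Conversely, the Hahn--Banach theorem provides a real annihilating measure $\tau$, of norm at most one, with $\int f\,d\tau=E_V(f)$. Constants belong to $T_V$, so its positive and negative parts have the same mass $c\leq1/2$. The pair $2\tau_\pm+(1-2c)\delta_0$ is matched and gives equality. This argument applies on any compact metric space, to any finite-dimensional space of continuous functions containing the constants.

A \emph{coupling} of $\mu$ and $\nu$ is a probability measure $\gamma$ on pairs $(x,y)$ whose marginals are $\mu$ and $\nu$. For any coupling,
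\begin{equation}\label{eq:transport}
 \int f\,d\mu-\int f\,d\nu\leq\int|f(x)-f(y)|\,d\gamma(x,y).
\end{equation}
It therefore suffices to couple each matched pair so that $x$ and $y$ are close on average.

This also shows what is lost in~\eqref{eq:Yudin}. Convolution with a positive kernel from $T_V$ sends $\mu$ and $\nu$ to the same measure. The mass is moved from $\mu$ to this common image and then on to $\nu$, and both displacements are paid for. We shall pay for only one.

\section{A coupling of measures with equal moments}\label{sec:coupling}

The construction is a piece of linear algebra, and it will serve on both the torus and the sphere. Its form comes from the square-root measurement of quantum information theory~\cite{HW}. The closest ideas known to us are the doubly stochastic matrix of Hoffman and Wielandt~\cite{HoffW}, formed from squared inner products of eigenvectors, and the coupling of a quantum state with itself used by De Palma and Trevisan~\cite{DPT}. We need no results from those papers.

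Vectors are columns, and $\norm{\cdot}_2$ denotes the Hilbert--Schmidt norm of a matrix.

\begin{lemma}\label{lem:coupling}
Let $X$ be a compact metric space, and let $v:X\to\C^D$ be continuous, with $|v(x)|=1$ for all $x$. Suppose that probability measures $\mu,\nu$ on $X$ satisfy
\[
 \int vv^*\,d\mu=\int vv^*\,d\nu=R^2,
\]
where $R$ is positive semidefinite. Let $R^{-1}$ be the inverse of $R$ on its range, extended by zero on its kernel. Then
\begin{equation}\label{eq:gamma}
 d\gamma(x,y)=\bigl|v(x)^*R^{-1}v(y)\bigr|^2\,d\mu(x)\,d\nu(y)
\end{equation}
is a coupling of $\mu$ and $\nu$.

Suppose also that $\varphi$ is continuous on $X$ and that
\[
 \int\varphi\,vv^*\,d\mu=\int\varphi\,vv^*\,d\nu=T.
\]
Then, for every $D\times D$ matrix $S$,
\begin{equation}\label{eq:correlation}
 \int\varphi(x)\overline{\varphi(y)}\,d\gamma(x,y)\geq2\operatorname{Re}\tr(TS^*)-\tr(SRS^*R),
\end{equation}
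and both sides are real.
\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection onto the range of $R$. If $Rz=0$, then $\int|z^*v|^2\,d\mu=\int|z^*v|^2\,d\nu=0$. Hence $Pv=v$ almost everywhere for both measures. For $\mu$-almost every $x$,
\[
 \int\bigl|v(x)^*R^{-1}v(y)\bigr|^2\,d\nu(y)=v(x)^*R^{-1}R^2R^{-1}v(x)=|Pv(x)|^2=1.
\]
Thus the first marginal of $\gamma$ is $\mu$. By symmetry the second is $\nu$.

The density in~\eqref{eq:gamma} equals $\tr\bigl(v(x)v(x)^*R^{-1}v(y)v(y)^*R^{-1}\bigr)$. Integration in $x$ and $y$ yields
\[
 \int\varphi(x)\overline{\varphi(y)}\,d\gamma=\tr(TR^{-1}T^*R^{-1})=\norm Y_2^2,
 \qquad Y=R^{-1/2}TR^{-1/2}.
\]
Put $Z=R^{1/2}SR^{1/2}$. Since $T=PTP$, we have $\tr(YZ^*)=\tr(TS^*)$. Also $\norm Z_2^2=\tr(SRS^*R)$. Now~\eqref{eq:correlation} is the inequality $\norm{Y-Z}_2^2\geq0$.
\end{proof}

The matrix $R$ depends on the measures, and we have almost no information about it. On the torus it will be enough to know the diagonal of $R^2$.

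\section{The cost of the coupling on the torus}\label{sec:torus}

Let $e_1,\ldots,e_d$ be the coordinate vectors of $\Z^d$.

\begin{proposition}\label{prop:discrete}
Let $(a_k)_{k\in\Z^d}$ be nonnegative numbers with finite support $\Lambda$ and $\sum_ka_k^2=1$. Suppose that probability measures $\mu,\nu$ on $\T^d$ have the same Fourier coefficients on $\Lambda-\Lambda$ and on each set $\Lambda-\Lambda+e_j$. Then they have a coupling $\gamma$ such that
\begin{equation}\label{eq:discrete}
 \int2\bigl(1-\cos(x_j-y_j)\bigr)\,d\gamma\leq\sum_{k\in\Z^d}(a_{k+e_j}-a_k)^2,\qquad j=1,\ldots,d.
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:coupling} to $v(x)=(a_ke^{ik\cdot x})_{k\in\Lambda}$. The entries of $vv^*$ are $a_ka_le^{i(k-l)\cdot x}$, so $\mu$ and $\nu$ determine the same matrix $R$. Its $k$th row and its $k$th column both have length $a_k$, because $R$ is Hermitian and $(R^2)_{kk}=a_k^2$. Let $\gamma$ be the coupling~\eqref{eq:gamma}. It does not depend on $j$.

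Fix $j$, write $e=e_j$, and put $\kappa=\sum_ka_ka_{k+e}$. For $\varphi(x)=e^{ix_j}$ the two measures determine the same matrix $T$, with entries
\[
 T_{kl}=a_ka_l\int e^{i(k-l+e)\cdot x}\,d\mu(x).
\]
Let $S$ be the shift: $S_{k,k+e}=1$ whenever $k$ and $k+e$ belong to $\Lambda$, and all other entries are zero. Since $T_{k,k+e}=a_ka_{k+e}$, we have $\tr(TS^*)=\kappa$.

For the other trace, extend $R$ by zero to all pairs of indices in $\Z^d$. The Cauchy--Schwarz inequality in $l$ gives
\[
 \tr(SRS^*R)=\sum_k\sum_lR_{k+e,l+e}R_{lk}\leq\sum_ka_{k+e}a_k=\kappa.
\]
By~\eqref{eq:correlation}, $\int\cos(x_j-y_j)\,d\gamma\geq2\kappa-\kappa=\kappa$. This is~\eqref{eq:discrete}, whose right-hand side equals $2-2\kappa$.
\end{proof}

Estimate~\eqref{eq:discrete} measures distance along chords. To replace chords by arcs without loss, we apply it on large covers of the torus.

\begin{theorem}\label{thm:transport}
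Let $\mu,\nu$ be matched on $V$. Let $u\in H_0^1(V/2)$ be nonnegative, with $\int u^2=1$. Then $\mu$ and $\nu$ have a coupling $\gamma$ such that
\begin{equation}\label{eq:general}
 \int|x_j-y_j|_\T^2\,d\gamma\leq\int|\partial_ju|^2,\qquad j=1,\ldots,d.
\end{equation}
In particular, if $V=\prod_j(-n_j,n_j)$, there is a coupling with
\begin{equation}\label{eq:box}
 \int|x_j-y_j|_\T^2\,d\gamma\leq\frac{\pi^2}{n_j^2},\qquad j=1,\ldots,d.
\end{equation}
\end{theorem}

\begin{proof}
The couplings of $\mu$ and $\nu$ form a weak-* compact set, and the left-hand sides of~\eqref{eq:general} are continuous on it. A nonnegative function in $H_0^1(V/2)$ is a limit, in that space, of nonnegative functions from $C_c^\infty(V/2)$. We may therefore assume that $u\in C_c^\infty(V/2)$.

For a positive integer $N$, let $\mu_N$ be the lift of $\mu$ under the map $x\mapsto Nx$ of $\T^d$. Thus the mass at each point is shared equally among its $N^d$ preimages. Then $\widehat{\mu_N}(k)=\widehat\mu(k/N)$ if $k\in N\Z^d$, and $\widehat{\mu_N}(k)=0$ otherwise. Define $\nu_N$ in the same way. These two measures are matched on $NV$.

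For large $N$ put
\[
 a_k=u(k/N)\Bigl(\sum_{l\in\Z^d}u(l/N)^2\Bigr)^{-1/2}.
\]
As $V$ is convex and symmetric, $\supp u-\supp u$ is a compact subset of $V$. So for large $N$ all the frequencies required in Proposition~\ref{prop:discrete} lie in $NV$. Let $\widetilde\gamma_N$ be the resulting coupling of $\mu_N$ and $\nu_N$. Its image $\gamma_N$ under $(x,y)\mapsto(Nx,Ny)$ is a coupling of $\mu$ and $\nu$.

For real $\theta$ put $s=|N\theta|_\T$. Then $s\leq\pi$ and $s/N\leq|\theta|_\T\leq\pi$. Consequently
\[
 2N^2(1-\cos\theta)\geq2N^2\Bigl(1-\cos\frac sN\Bigr)\geq\Bigl(1-\frac{\pi^2}{12N^2}\Bigr)s^2.
\]
Together with~\eqref{eq:discrete}, this gives
\[
 \Bigl(1-\frac{\pi^2}{12N^2}\Bigr)\int|x_j-y_j|_\T^2\,d\gamma_N\leq N^2\sum_k(a_{k+e_j}-a_k)^2.
\]
The right-hand side is a quotient of Riemann sums and tends to $\int|\partial_ju|^2$. Any weak-* limit point of the $\gamma_N$ satisfies~\eqref{eq:general}.

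For the box, take $u$ proportional to $\prod_j\cos(\pi\xi_j/n_j)$ on $\prod_j(-n_j/2,n_j/2)$. Then $\int|\partial_ju|^2=\pi^2/n_j^2$.
\end{proof}

Each inequality in~\eqref{eq:box} is sharp. Put
\begin{equation}\label{eq:lattices}
 \Gamma=\prod_{j=1}^d\frac{2\pi}{n_j}\Z,\qquad
 \Gamma'=\Gamma+\Bigl(\frac\pi{n_1},\ldots,\frac\pi{n_d}\Bigr),
\end{equation}
regarded as finite subsets of $\T^d$. The uniform probability measures on $\Gamma$ and $\Gamma'$ are matched on the box, since their Fourier coefficients vanish outside $\prod_jn_j\Z$. For $x\in\Gamma$ and $y\in\Gamma'$ we always have $|x_j-y_j|_\T\geq\pi/n_j$. Hence the largest quadratic Wasserstein distance between two measures matched on the box is exactly $h_\n$.

\section{The Favard constant for a rectangular spectrum}\label{sec:Favard}

A single coupling controls all the coordinates in~\eqref{eq:box}, so we can treat anisotropic classes at no extra cost. Call a continuous function $\Omega:[0,\infty)^d\to[0,\infty)$ an \emph{admissible modulus} if it vanishes at the origin, is subadditive and nondecreasing in each variable, and the function
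\[
 (s_1,\ldots,s_d)\longmapsto\Omega(\sqrt{s_1},\ldots,\sqrt{s_d})
\]
is concave. Let $H^\Omega$ be the class of functions on $\T^d$ satisfying
\[
 |f(x)-f(y)|\leq\Omega\bigl(|x_1-y_1|_\T,\ldots,|x_d-y_d|_\T\bigr).
\]
If $\omega$ is a concave modulus of continuity and $1\leq p\leq2$, then $\omega\bigl((\sum_jt_j^p)^{1/p}\bigr)$ is admissible. So is any sum $\sum_j\omega_j(t_j)$ of concave moduli of continuity.

\begin{theorem}\label{thm:Favard}
For every $d\geq1$, every $\n$, and every admissible modulus $\Omega$,
\begin{equation}\label{eq:FavardOmega}
 \sup_{f\in H^\Omega}E_\n(f)=\frac12\,\Omega\Bigl(\frac\pi{n_1},\ldots,\frac\pi{n_d}\Bigr).
\end{equation}
In particular,
\begin{equation}\label{eq:Kexact}
 K(\n)=\frac\pi2\Bigl(\frac1{n_1^2}+\dots+\frac1{n_d^2}\Bigr)^{1/2}.
\end{equation}
\end{theorem}

\begin{proof}
Let $f\in H^\Omega$, let $\mu,\nu$ be matched on the box, and choose $\gamma$ as in~\eqref{eq:box}. Apply Jensen's inequality to the vector with coordinates $|x_j-y_j|_\T^2$. Since $\Omega$ is nondecreasing,
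\[
 \int|f(x)-f(y)|\,d\gamma\leq\Omega\Bigl(\frac\pi{n_1},\ldots,\frac\pi{n_d}\Bigr).
\]
The upper bound follows from~\eqref{eq:dual} and~\eqref{eq:transport}.

For the lower bound put
\[
 f(x)=\Omega\Bigl(\dist\Bigl(x_1,\frac{2\pi}{n_1}\Z\Bigr),\ldots,\dist\Bigl(x_d,\frac{2\pi}{n_d}\Z\Bigr)\Bigr).
\]
Monotonicity and subadditivity show that $f\in H^\Omega$. This function vanishes on $\Gamma$ and equals $\Omega(\pi/n_1,\ldots,\pi/n_d)$ on $\Gamma'$. Using the uniform measures on these two sets in~\eqref{eq:dual} completes the proof of~\eqref{eq:FavardOmega}. Formula~\eqref{eq:Kexact} is the case $\Omega(t)=(\sum_jt_j^2)^{1/2}$.
\end{proof}

Thus the distance to the lattice $\Gamma$ takes the place of the sawtooth function. When all the $n_j$ equal $n$, the constant is $\pi\sqrt d/(2n)$. For the class $|f(x)-f(y)|\leq\rho(x,y)^\alpha$, with $0<\alpha\leq1$, it is $\frac12(\pi\sqrt d/n)^\alpha$.

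The theorem also determines the asymptotic constant for algebraic polynomials on the cube. Let $A(n,d)$ be the supremum, over functions on $[-1,1]^d$ with Euclidean Lipschitz constant at most one, of the uniform distance to the polynomials of degree less than $n$ in each variable. Nikol'skii~\cite{Nikolskii} proved that $nA(n,1)\to\pi/2$.

\begin{proposition}\label{prop:cube}
For all $n$ and $d$,
\[
 \sqrt d\,A(n,1)\leq A(n,d)\leq\frac{\pi\sqrt d}{2n}.
\]
Consequently $nA(n,d)\to\pi\sqrt d/2$ as $n\to\infty$.
\end{proposition}

\begin{proof}
The substitution $x_j=\cos\theta_j$ does not increase the Lipschitz constant. The new function is even in each variable, so by averaging its best approximant may be chosen even in each variable too. Such an approximant is an algebraic polynomial in the $x_j$. Thus~\eqref{eq:Kexact} gives the upper bound.

For the lower bound, let $g$ have Lipschitz constant at most one on $[-1,1]$. Take a pair $\mu,\nu$ which attains its best approximation in the analogue of~\eqref{eq:dual}. The product measures $\mu^{\otimes d}$ and $\nu^{\otimes d}$ agree on polynomials of degree less than $n$ in each variable. Test them on $d^{-1/2}\sum_jg(x_j)$, whose Lipschitz constant is at most one, and take the supremum over $g$.
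\end{proof}

\section{The Jackson constant}\label{sec:Jackson}

We now drop all assumptions on the modulus of continuity.

\begin{theorem}\label{thm:Jackson}
For every continuous function $f$ on $\T^d$ and every positive integer $m$,
\begin{equation}\label{eq:JacksonD}
 E_\n(f)\leq\frac{m+1}2\,\omega\Bigl(f,\frac{h_\n}m\Bigr).
\end{equation}
In particular, $E_\n(f)\leq\omega(f,h_\n)$. For fixed $\n$, the best constant in~\eqref{eq:JacksonD} is at least
\begin{equation}\label{eq:JacksonLower}
 \frac{m+1}2\prod_{j=1}^d\Bigl(1-\frac1{n_j}\Bigr).
\end{equation}
Hence, in each dimension, $(m+1)/2$ is the least constant valid for all $\n$.
\end{theorem}

\begin{proof}
Put $\delta=h_\n/m$. Dividing a shortest path from $x$ to $y$ into pieces of length at most $\delta$, we obtain
\begin{equation}\label{eq:pieces}
 |f(x)-f(y)|\leq\Bigl(1+\frac{\rho(x,y)}\delta\Bigr)\omega(f,\delta).
\end{equation}
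By the Cauchy--Schwarz inequality, the coupling in~\eqref{eq:box} satisfies $\int\rho\,d\gamma\leq h_\n$. Now~\eqref{eq:dual} and~\eqref{eq:transport} give~\eqref{eq:JacksonD}.

For~\eqref{eq:JacksonLower} we may assume that every $n_j\geq2$. As in Korneichuk's example in one variable, we widen all the gaps of an equally spaced grid except one. For $n\geq2$ and small $\varepsilon>0$, consider the points
\[
 \theta_l=l\Bigl(\frac\pi n+\varepsilon\Bigr),\qquad l=0,\ldots,2n-1,
\]
on the circle. Trigonometric polynomials of degree less than $n$ interpolate arbitrary data at any $2n-1$ of them. So the real measures on these points which annihilate all such polynomials form a line. This line depends continuously on $\varepsilon$, and at $\varepsilon=0$ it is spanned by the weights $(-1)^l$.

It follows that for small $\varepsilon$ there are probability measures $\mu^{(n)}$ on the points with even index, and $\nu^{(n)}$ on those with odd index, which are matched on $(-n,n)$. All their weights tend to $1/n$ as $\varepsilon\to0$. Every point with even index, except $\theta_0$, is at distance at least $\pi/n+\varepsilon$ from $\supp\nu^{(n)}$.

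The products $\mu=\bigotimes_j\mu^{(n_j)}$ and $\nu=\bigotimes_j\nu^{(n_j)}$ are matched on the box. Let $G$ be the set of atoms of $\mu$ with no coordinate equal to $\theta_0$. Then $\mu(G)\to\prod_j(1-1/n_j)$ as $\varepsilon\to0$. For fixed $\varepsilon$ we can choose $0<\eta<\delta$ so that the distance from $G$ to $\supp\nu$ is at least $h_\n+\eta$. Put
\[
 \psi(t)=\sum_{l=0}^m\min\Bigl\{1,\frac{(t-l\delta)_+}\eta\Bigr\},\qquad
 f(x)=\psi\bigl(\dist(x,\supp\nu)\bigr).
\]
The function $\psi$ is nondecreasing, and telescoping shows that $\psi(t+\delta)-\psi(t)\leq1$. Hence $\omega(f,\delta)\leq1$. Moreover, $f$ is nonnegative, vanishes on $\supp\nu$, and equals $m+1$ on $G$. By~\eqref{eq:dual}, $E_\n(f)\geq\frac12(m+1)\mu(G)$. Let $\varepsilon$ tend to zero.
\end{proof}

\section{The Bohr constant and linear methods}\label{sec:Bohr}

In one variable $K(n)=H(n)$, and a convolution operator attains this value. Neither statement survives in higher dimensions. The next theorem is the counterpart, for the Lipschitz class, of the strict inequalities in~\cite{Solyanik}. Its first part uses the same standard averaging argument as that paper.

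\begin{theorem}\label{thm:Bohr}
Let $A$ be a linear map from the smooth functions on $\T^d$ to $T_\n$, and let $M$ be the supremum of $\norm{f-Af}_\infty$ over smooth $f$ with $\Lip f\leq1$. Then
\begin{equation}\label{eq:Bohr}
 M\geq H(\n)\geq\pi\int_{[0,1]^d}\Bigl(\sum_{j=1}^d\frac{t_j^2}{n_j^2}\Bigr)^{1/2}dt.
\end{equation}
For $d\geq2$ the last quantity is strictly greater than $K(\n)$.
\end{theorem}

\begin{proof}
We may assume that $M$ is finite. Then $\norm{Af}_\infty\leq\norm f_\infty+M\Lip f$, so $A$ is continuous in the $C^1$ norm. Extend it complex-linearly, and let $c_k(f)$ be the $k$th Fourier coefficient of $Af$.

Let $f\perp T_\n$ be smooth, with $\Lip f\leq1$, and write $f_y=f(\cdot+y)$. Integrals in $y$ are taken against normalized Haar measure. For each frequency $k$ in the box, the function $\int f_ye^{-ik\cdot y}\,dy$ is zero. Therefore
\[
 \int(Af_y)(-y)\,dy=\sum_kc_k\Bigl(\int f_ye^{-ik\cdot y}\,dy\Bigr)=0.
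\]
It follows that $|f(0)|=\bigl|\int(f_y-Af_y)(-y)\,dy\bigr|\leq M$. Translation gives $\norm f_\infty\leq M$. Mollification preserves orthogonality to $T_\n$ and does not increase the Lipschitz constant. Hence $H(\n)\leq M$.

Now subtract from $\dist(x,\Gamma)$ its mean value. The result is $\Gamma$-periodic with mean zero, so it is orthogonal to $T_\n$. Its modulus at the origin is the mean value of $\dist(x,\Gamma)$, which is the last expression in~\eqref{eq:Bohr}.

Finally, the vector $(\pi t_j/n_j)_{j=1}^d$ has a mean of length $h_\n/2=K(\n)$. For $d\geq2$ its direction is not constant, so the mean of its length is strictly larger.
\end{proof}

For example, in two variables,
\[
 K(n,n)=\frac\pi{\sqrt2\,n}\approx\frac{2.2214}n,\qquad
 H(n,n)\geq\frac{\pi\bigl(\sqrt2+\log(1+\sqrt2)\bigr)}{3n}\approx\frac{2.4039}n.
\]
For equal degrees, the ratio of the lower bound in~\eqref{eq:Bohr} to $K(\n)$ does not depend on $n$. By the law of large numbers it tends to $2/\sqrt3$ as $d\to\infty$. So no choice of a kernel independent of the function, whether positive or not, could have led to~\eqref{eq:Kexact} for $d\geq2$.

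\section{Convex spectra}\label{sec:convex}

\begin{theorem}\label{thm:convex}
Let $V\subset\R^d$ be a bounded open convex set, symmetric about the origin. Every continuous function $f$ on $\T^d$ satisfies
\begin{equation}\label{eq:convex}
 E_V(f)\leq\sqrt{\lambda_1(V)}\,\Lip f,\qquad
 E_V(f)\leq\omega\bigl(f,2\sqrt{\lambda_1(V)}\bigr).
\end{equation}
\end{theorem}

\begin{proof}
Use Theorem~\ref{thm:transport} with the nonnegative first Dirichlet eigenfunction of $V/2$, and sum~\eqref{eq:general} over $j$. Every matched pair then has a coupling with
\[
 \int\rho^2\,d\gamma\leq\lambda_1(V/2)=4\lambda_1(V).
\]
Thus $\int\rho\,d\gamma\leq2\sqrt{\lambda_1(V)}$. Apply~\eqref{eq:dual} and~\eqref{eq:transport}. For the second estimate use also~\eqref{eq:pieces}, which holds for every $\delta>0$, with $\delta=2\sqrt{\lambda_1(V)}$.
\end{proof}

For the ball of radius $r$ we have $\sqrt{\lambda_1(V)}=j_{d/2-1}/r$, where $j_{d/2-1}$ is the first positive zero of the Bessel function $J_{d/2-1}$. The preceding sections show that neither constant in~\eqref{eq:convex} can be lowered for all $V$ at once. We do not know the exact constants for the ball when $d\geq2$.

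\section{Lipschitz functions on the sphere}\label{sec:sphere}

Let $S^d\subset\R^{d+1}$, $d\geq2$, carry normalized surface measure $\sigma$. Denote by $\mathcal P_L$ the real spherical polynomials of degree at most $L$, and by $E_L(f)$ the uniform distance from $f$ to $\mathcal P_L$. Let $t_L$ be the largest zero of the polynomial of degree $L+1$ orthogonal on $[-1,1]$ with weight $(1-t^2)^{(d-2)/2}$.

For functions with Lipschitz constant one in the chordal distance $|x-y|$, the positive kernel method of Newman and Shapiro~\cite{NS} gives a polynomial of degree $2L$ with error at most $\sqrt{2-2t_L}$. With one more degree, the coupling halves this bound.

\begin{theorem}\label{thm:sphere}
If $|f(x)-f(y)|\leq|x-y|$ on $S^d$, then
\begin{equation}\label{eq:sphere}
 E_{2L+1}(f)\leq\frac12\sqrt{2-2t_L},\qquad L=0,1,2,\ldots.
\end{equation}
For $L=0$ and $L=1$ the estimate is sharp in every dimension.
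\end{theorem}

In place of the Cauchy--Schwarz step of Proposition~\ref{prop:discrete} we use the concavity theorem of Wigner and Yanase~\cite{WY}; see also Lieb~\cite{Lieb}. It states that, for a Hermitian matrix $S$, the function $B\mapsto\tr(SB^{1/2}SB^{1/2})$ is concave on positive semidefinite matrices.

\begin{proof}
In the orthonormal polynomials for the above weight, multiplication by $t$ on degrees at most $L$ is represented by a Jacobi matrix with nonnegative entries. Its largest eigenvalue is $t_L$, with a nonnegative eigenvector. This eigenvector defines a polynomial $g$ of degree at most $L$ such that, for every $x\in S^d$,
\begin{equation}\label{eq:g}
 \int g(x\cdot w)^2\,d\sigma(w)=1,\qquad
 \int(x\cdot w)\,g(x\cdot w)^2\,d\sigma(w)=t_L.
\end{equation}
The coefficients of $g$ in zonal harmonics are nonnegative. Hence the integral operator $G$ with kernel $g(x\cdot w)$ is positive semidefinite, with range in $\mathcal P_L$.

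Give $\mathcal P_L$ the inner product of $L^2(\sigma)$, and let $v(x)\in\mathcal P_L$ be the function $w\mapsto g(x\cdot w)$. This is a unit vector, and $\int vv^*\,d\sigma=G^2$.

Let $\mu,\nu$ be probability measures which agree on $\mathcal P_{2L+1}$. The entries of $vv^*$ have degree at most $2L$ in $x$. So Lemma~\ref{lem:coupling} applies, with each coordinate function $x_j$ as $\varphi$. Call the corresponding matrices $R$ and $T_j$. Let $S_j$ be multiplication by $w_j$ followed by orthogonal projection onto $\mathcal P_L$. By~\eqref{eq:g},
\[
 \sum_j\tr(T_jS_j)=\iint(x\cdot w)\,g(x\cdot w)^2\,d\sigma(w)\,d\mu(x)=t_L.
\]

Now consider
\[
 \mathcal W(B)=\sum_j\tr\bigl(S_jB^{1/2}S_jB^{1/2}\bigr).
\]
This function is concave. It is invariant under conjugation of $B$ by rotations, because a rotation transforms the family $(S_j)$ by an orthogonal matrix. The average of $R^2=\int vv^*\,d\mu$ over all such conjugations is $G^2$. Therefore
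\[
 \mathcal W(R^2)\leq\mathcal W(G^2)=\iint(x\cdot w)\,g(x\cdot w)^2\,d\sigma(x)\,d\sigma(w)=t_L.
\]
Summing~\eqref{eq:correlation} over $j$ gives $\int x\cdot y\,d\gamma\geq t_L$. Hence $\int|x-y|\,d\gamma\leq\sqrt{2-2t_L}$, and~\eqref{eq:sphere} follows from the analogues of~\eqref{eq:dual} and~\eqref{eq:transport}.

For sharpness it suffices to find two finite sets whose uniform measures agree on $\mathcal P_{2L+1}$ and whose mutual inner products are at most $t_L$. The distance to one of the sets is then extremal. For $L=0$ we have $t_0=0$; take $\{\pm e_1\}$ and $\{\pm e_2\}$. For $L=1$ we have $t_1=(d+1)^{-1/2}$; take the points $\pm e_j$ and the vertices of the cube $(d+1)^{-1/2}\{-1,1\}^{d+1}$. For both sets the moments of degrees one and three vanish, and the matrix of second moments is $I/(d+1)$.
\end{proof}

Several questions remain. We have not found the exact constants on the sphere for $L\geq2$, or for spherical spectra on the torus. Theorem~\ref{thm:Favard} does not cover the $\ell^p$ distances with $p>2$, complex-valued functions, or classes of higher smoothness. Finally, our proof passes through the dual problem. It gives the exact error on the class, but no formula for a polynomial which achieves it.

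\end{document}
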